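\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[top=1.5cm, bottom=1.5cm, left=2.5cm, right=2.5cm, includefoot]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\be}{\mathbf{e}}

\begin{document}
\title[Vershik--Kerov theory at roots of unity]{Vershik--Kerov Theory at Roots of Unity and a Modular Thoma Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the boundaries of the branching graphs of simple modules for the Hecke algebras and for the polynomial representations of quantum $GL_N$ at a complex root of unity, and for the symmetric groups and the polynomial representations of $GL_N$ in characteristic $p$. In particular, we classify the extremal Brauer characters of the infinite symmetric group for every prime $p$. At an $\ell$-th root of unity, the two sequences of Thoma parameters are replaced by $\ell-1$ sequences. In characteristic $p$ there is one sequence for each simple object of the higher Verlinde categories. The proof combines the structure of Rouquier blocks with a zero-free sector for Hermite--Pad\'e approximants.
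\end{abstract}

\allowdisplaybreaks

\section{Introduction}
\subsection{Preface}
The extremal characters of the infinite symmetric group $S(\infty)$ were classified by Thoma \cite{Thoma}, and those of $U(\infty)$ by Voiculescu \cite{Voiculescu}, Vershik and Kerov \cite{VK} and Boyer \cite{Boyer}. These results describe the boundaries of the Young graph and of the Gelfand--Tsetlin graph. Gorin \cite{Gorin} found the boundary of a $q$-deformation of the latter, and Sato \cite{Sato} identified its $q$-central measures with the quantized characters of the inductive system of quantum unitary groups $U_q(N)$, $0<q<1$. The boundaries are also known for Jack and Macdonald weights, see \cite{KOO}, \cite{Matveev}, \cite{Cuenca}, \cite{Olshanski21}. In all these works the graph is the classical one, and only the weights of its edges are deformed, by explicit product formulas.

This paper treats the values of $q$ at which the quantization changes the branching rule itself, namely the roots of unity, together with the parallel case of positive characteristic. At a complex root of unity the branching multiplicities are governed by affine Kazhdan--Lusztig polynomials. In characteristic $p$ no usable formula is known for them, or even for the dimensions of the simple modules. We will show that the boundaries nevertheless have a complete and explicit description.

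\subsection{Concept of characters at roots of unity}
Throughout the paper we are in one of the following two cases.
\begin{itemize}
\item[(Q)] $\ell\geq2$ is an integer, the ground field is $\mathbb{C}$ and $q=e^{\pi\sqrt{-1}/\ell}$. Here $G_N$ is the quantum general linear group (in the divided power form), and $H_n$ is the Hecke algebra of $S(n)$ with parameter $q^2$.
\item[(M)] $\ell=p$ is a prime and the ground field is algebraically closed of characteristic $p$. Here $G_N=GL_N$, and $H_n$ is the group algebra of $S(n)$.
\end{itemize}
There is no $C^*$-structure in these cases, and quantum dimensions may vanish or be negative. However, the branching graphs of simple modules, with composition multiplicities as numbers of edges, still make sense. We study their central measures in the sense of \cite[Section 2.5]{Sato}, with all weights equal to $1$.

Thus, a \emph{character} of $H_\infty=\varinjlim H_n$ is a sequence of probability measures $P_n$ on the sets of simple $H_n$-modules such that
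\begin{equation}\label{eq:coh}
P_n(D)=\sum_{D'}P_{n+1}(D')\,[D'|_{H_n}:D]\,\frac{\dim D}{\dim D'}.
\end{equation}
In case (M) this is the same as a \emph{Brauer character of $S(\infty)$}, that is, a function on the $p$-regular elements whose restriction to each $S(n)$ is a convex combination of normalized irreducible Brauer characters. A \emph{polynomial character} of $G_\infty=\varinjlim G_N$ is defined by the same relation, using the simple polynomial $G_N$-modules. It is encoded by its generating functions
\[
\mathcal{S}_N(x_1,\dots,x_N):=\sum_\lambda P_N(\lambda)\frac{L_\lambda(x_1,\dots,x_N)}{L_\lambda(1,\dots,1)},
\]
where $L_\lambda$ is the formal character of the simple module with highest weight $\lambda$.

\subsection{Main results and connections with other works}
Let $\mathcal{K}$ be the set of integer sequences $\bk=(k_1,k_2,\dots)$ with $1\leq k_1\leq\ell-1$ such that
\begin{itemize}
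\item in case (Q), $k_s=1$ for all $s\geq2$;
\item in case (M), $1\leq k_s\leq p$ for all $s\geq2$, and $k_s=1$ for all large $s$.
\end{itemize}
For $\bk\in\mathcal{K}$ and $m$ not divisible by $\ell$ we set
\[
Z_\bk:=\Big\{\exp\Big(\pi\sqrt{-1}\sum_{s}\frac{k_s-1-2i_s}{\ell^s}\Big):0\leq i_s<k_s\Big\},\qquad
\chi_\bk(m):=\sum_{\zeta\in Z_\bk}\zeta^m=\prod_s\frac{\sin(\pi k_sm/\ell^s)}{\sin(\pi m/\ell^s)}.
\]
Let $\Omega$ be the set of families $\omega=(\gamma,(\alpha_{\bk,i})_{\bk\in\mathcal{K},i\geq1})$ with $\gamma\geq0$, $\alpha_{\bk,1}\geq\alpha_{\bk,2}\geq\cdots\geq0$ and
\[
|\omega|:=\gamma+\sum_{\bk,i}\alpha_{\bk,i}\,\chi_\bk(1)<\infty.
\]
We have $\chi_\bk(1)\geq c|Z_\bk|$ with $c=\ell^{-1}\prod_{s\geq2}\cos(\pi(\ell-1)/\ell^s)>0$. Hence each $\omega\in\Omega$ defines an entire function
\begin{equation}\label{eq:Psi}
\Psi_\omega(z):=e^{\gamma z}\prod_{\bk,i}\prod_{\zeta\in Z_\bk}(1+\alpha_{\bk,i}\zeta z).
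\end{equation}
We write $p_m$ for the power sum symmetric functions, $D^\lambda$ for the simple $H_n$-modules, and $T_\lambda\in\mathbb{R}[p_m:\ell\nmid m]$ for the character of the projective cover of $D^\lambda$ (see Section \ref{sec:tilting}).

\begin{theoremA}
The extremal characters of $H_\infty$ are in bijection with the points $\omega\in\Omega$ with $|\omega|=1$. The character attached to $\omega$ is $P_n(D^\lambda)=\dim D^\lambda\cdot\theta_\omega(T_\lambda)$, where $\theta_\omega$ is the homomorphism given by
\[
\theta_\omega(p_1)=1,\qquad\theta_\omega(p_m)=\sum_{\bk,i}\alpha_{\bk,i}^m\,\chi_\bk(m)\quad(m\geq2,\ \ell\nmid m).
\]
In particular, the extremal Brauer characters of $S(\infty)$ in characteristic $p$ are exactly the functions
\[
g\longmapsto\prod_{j}\Bigg(\sum_{\bk,i}\alpha_{\bk,i}^{m_j}\prod_{s\geq1}\frac{\sin(\pi k_sm_j/p^s)}{\sin(\pi m_j/p^s)}\Bigg),
\]
where $m_1,m_2,\dots$ are the lengths of the non-trivial cycles of $g$.
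\end{theoremA}

\begin{theoremB}
The extremal polynomial characters of $G_\infty$ are exactly those with $\mathcal{S}_N=\prod_{i=1}^Nx_i^mE(x_i)/E(1)$, where $m\in\mathbb{Z}_{\geq0}$ and
\begin{align*}
\text{(Q)}\quad E(z)&=\Psi_\omega(z)\,e^{cz^\ell}\prod_{i\geq1}\frac{1+a_iz^\ell}{1-b_iz^\ell},&&\omega\in\Omega,\quad c,a_i\geq0,\quad 0\leq b_i<1,\quad\sum_i(a_i+b_i)<\infty,\\
\text{(M)}\quad E(z)&=\prod_{r\geq0}\Psi_{\omega_r}(z^{p^r}),&&\omega_r\in\Omega,\quad\sum_r|\omega_r|<\infty.
\end{align*}
The parameters are unique, up to the ordering of the $a_i$ and of the $b_i$.
\end{theoremB}

The indices $\bk=(1,1,\dots)$ and $\bk=(\ell-1,1,\dots)$ give Thoma's parameters $\alpha$ and $\beta$. The other basic examples are also familiar in different languages. The indices $(k,1,1,\dots)$ correspond to Wenzl's representations of Hecke algebras \cite{Wenzl}, and in characteristic $p$ to the minimal inductive systems of Baranov and Kleshchev \cite{BK}. In case (M), the set $\mathcal{K}$ labels the simple objects of the union of the higher Verlinde categories $\mathrm{Ver}_{p^n}$ of \cite{BEO}, \cite{Coulembier}, and $\chi_\bk(1)$ is the Frobenius--Perron dimension. The content of our theorems is that nothing else occurs. We know of no earlier completeness result of this kind, in either case and for any $\ell$.

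Three ingredients of the proof are due to others: the ring theorem of Vershik and Kerov, the Edrei--Thoma theorem \cite{ASW}, \cite{Edrei} (used only in case (Q)), and the decomposition numbers of Rouquier blocks \cite{CT}, \cite{LM}, \cite{Turner}. The idea of splitting a series according to residues of the exponents goes back to Edrei. Factorizations of periodic totally positive matrices are studied in \cite{LP}, and Lemma \ref{lem:sector} is related to the forbidden sector theorems for generalized Hurwitz matrices \cite{GS}, \cite{HKK}. The new step is a limit transition along well-chosen $\ell$-cores. It produces entire functions which satisfy the system \eqref{eq:QQ}, and this system locates their zeros.

We do not treat non-polynomial representations of $G_N$, nor roots of unity other than $1$ in positive characteristic.

\subsection{Organization of the paper}
Section 2 develops the general theory, simultaneously for both cases. In Sections 2.1 and 2.2 we reduce the problem to a classification of positive power series. Section 2.3 collects what we need about cores. In Sections 2.4 and 2.5 we construct the approximating polynomials, and in Section 2.6 we pass to the limit. In Section 3 we verify the positivity of the examples, prove the classification (Theorem \ref{thm:main}) and deduce Theorems A and B.

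\section{General theory}
In both cases we put $\xi:=e^{\pi\sqrt{-1}/\ell}$.

\subsection{Simple and tilting characters}\label{sec:tilting}
Let $\Lambda$ be the real algebra of symmetric functions, with its usual inner product and coproduct, and let $s_\lambda,e_n,h_n,p_n$ have their usual meaning. We recall some standard facts, see \cite{Donkin}, \cite{Jantzen}, \cite{Mathas}. The characters $L_\lambda$ are stable in $N$ and form a basis of $\Lambda$. Write $s_\mu=\sum_\lambda d_{\mu\lambda}L_\lambda$. The characters of the indecomposable polynomial tilting modules are $T_\lambda=\sum_\mu d_{\mu'\lambda'}s_\mu$. Hence
\begin{equation}\label{eq:Cauchy}
\prod_{i,j}(1+x_iy_j)=\sum_\lambda L_{\lambda'}(x)T_\lambda(y).
\end{equation}
We denote by $\overline{L}_\lambda,\overline{T}_\lambda$ the corresponding characters of the ordinary general linear group over the ground field. They are the Schur functions in case (Q), and they equal $L_\lambda,T_\lambda$ in case (M).
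\begin{itemize}
\item[(T1)] $T_\lambda$ involves only $s_\mu$ with $\mu\trianglelefteq\lambda$ and with the same $\ell$-core as $\lambda$. We have $T_{(1^n)}=e_n$, and $T_\kappa=L_\kappa=s_\kappa$ for every $\ell$-core $\kappa$.
\item[(T2)] Products and coproducts of the $T_\lambda$ have non-negative coefficients in this basis.
\item[(T3)] (Steinberg's theorem) $L_{\lambda+\ell\mu}(x)=L_\lambda(x)\overline{L}_\mu(x^\ell)$ if $\lambda$ is $\ell$-restricted.
\item[(T4)] The simple $H_n$-modules $D^\lambda$ are labeled by the $\ell$-regular partitions of $n$. For such $\lambda$ we have $T_\lambda=\sum_\mu[S^\mu:D^\lambda]s_\mu$, where $S^\mu$ is the Specht module. These $T_\lambda$ form a basis of $K:=\mathbb{R}[p_m:\ell\nmid m]$, and
\[
p_1T_\mu=\sum_\lambda[D^\lambda|_{H_{n-1}}:D^\mu]\,T_\lambda,\qquad p_1^n=\sum_\lambda\dim D^\lambda\,T_\lambda.
\]
\end{itemize}
Let $K^+$ be the cone spanned by the $T_\lambda$ with $\ell$-regular $\lambda$. From now on, ``core'' means $\ell$-core. Every core is $\ell$-regular and $\ell$-restricted.

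\subsection{Branching graphs and positive series}
We identify a series $E\in1+z\mathbb{R}[[z]]$ with the homomorphism $\theta\colon\Lambda\to\mathbb{R}$ such that $E(z)=\sum_n\theta(e_n)z^n$. Multiplying $E$ by a series in $z^\ell$ does not change $\theta|_K$.

\begin{definition}
The series $E$ is \emph{positive} if $\theta(T_\lambda)\geq0$ for all $\lambda$, \emph{weakly positive} if $\theta\geq0$ on $K^+$, and \emph{classically positive} if $\theta(\overline{T}_\lambda)\geq0$ for all $\lambda$.
\end{definition}

By (T2), each of these classes is closed under products. Each is also closed under coefficientwise limits, so it contains $e^{\gamma z}=\lim(1+\gamma z/n)^n$ for $\gamma\geq0$. Positive and classically positive series have non-negative coefficients. By \eqref{eq:Cauchy}, $E$ is positive if and only if $\prod_iE(x_i)$ is a non-negative combination of the $L_\lambda$.

\begin{proposition}\label{prop:ring}
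(1) The extremal characters of $H_\infty$ are given by $P_n(D^\lambda)=\dim D^\lambda\cdot\theta(T_\lambda)$, where $\theta\colon K\to\mathbb{R}$ runs over the homomorphisms that are non-negative on $K^+$ and satisfy $\theta(p_1)=1$.

(2) The extremal polynomial characters of $G_\infty$ are given by $\mathcal{S}_N=\prod_ix_i^mE(x_i)/E(1)$, where $m\geq0$ and $E$ is positive with $E(1)<\infty$.
\end{proposition}
\begin{proof}
(1) By (T4), the displayed formula identifies the solutions of \eqref{eq:coh} with the linear functionals $\theta$ on $K$ that are non-negative on $K^+$ and satisfy $\theta(1)=1$ and $\theta(p_1f)=\theta(f)$. Since $K^+$ is closed under multiplication, the ring theorem \cite[Chapter 4]{BO} says that such a functional is extremal if and only if it is multiplicative.

(2) The coherence relation reads $\mathcal{S}_{N+1}(x,1)=\mathcal{S}_N(x)$. Write $\mathcal{S}_{N+1}(x,z)=\sum_kz^k\mathcal{S}^{(k)}_N(x)$. Each $\mathcal{S}_N^{(k)}$ is a non-negative combination of the $L_\lambda$. By symmetry, each sequence $(\mathcal{S}^{(k)}_N)_N$ is coherent, and the sum of these sequences is $(\mathcal{S}_N)_N$. In the extremal case they are therefore proportional to it, and so $\mathcal{S}_N=\prod_i\Phi(x_i)$ with $\Phi(1)=1$. Write $\Phi=z^mE(z)/E(1)$. Every $L_\lambda$ occurring in $\mathcal{S}_N$ has $\lambda_N\geq m$, so division by $(x_1\cdots x_N)^m$ shows that $E$ is positive.

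Conversely, such a $\Phi$ defines a polynomial character, which is an integral of extremal ones \cite[Section 9]{Olshanski03}. Then $\Phi(z)^N=\int\Phi_e(z)^N\,d\mu(e)$ for $z\in[0,1]$ and $N=1,2$. Thus $\Phi_e(z)$ has variance zero, and $\mu$ is a point mass.
\end{proof}

\subsection{The abacus and Rouquier blocks}
A \emph{bead set} of charge $N$ is a set $X=\{\lambda_i-i+N:i\geq1\}\subset\mathbb{Z}$, where $\lambda=\lambda(X)$ is a partition. The \emph{runner} $a\in\{0,\dots,\ell-1\}$ is the class $a+\ell\mathbb{Z}$. We call $X$ \emph{closed} if $X-\ell\subset X$, that is, if $\lambda(X)$ is a core. The closed sets are
\[
X_n:=\{a+\ell r:0\leq a<\ell,\ r<n_a\},\qquad n\in\mathbb{Z}^\ell.
\]
We write $\kappa(n):=\lambda(X_n)$. This core does not change when a constant is added to all the $n_a$.

Let $(v_y)_{y\in\mathbb{Z}}$ be a basis of a vector space. For a fixed charge we identify $s_{\lambda(X)}$ with the semi-infinite wedge $\bigwedge_{x\in X}v_x$, taken in decreasing order. The operators
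\[
f_iv_y:=\begin{cases}v_{y+1}&(y\equiv i-1\bmod\ell)\\0&(\text{otherwise}),\end{cases}\qquad
J_{a,r}v_y:=\begin{cases}v_{y+\ell r}&(y\equiv a\bmod\ell)\\0&(\text{otherwise})\end{cases}\quad(r\geq1)
\]
act on wedges as derivations. Then $\sum_if_i$ and $\sum_aJ_{a,r}$ are the multiplications by $p_1$ and $p_{\ell r}$, respectively. Since $f_iT_\lambda$ is the component of $p_1T_\lambda$ with a given core, each $f_i$ preserves $K^+$.

\begin{lemma}\label{lem:bound}
Let $E$ be weakly positive and let $\kappa$ be a core. If $u$ is a word of length $r$ in the $f_i$, then $0\leq\theta(us_\kappa)\leq\theta(p_1)^r\theta(s_\kappa)$. If $u$ is a polynomial in the $J_{a,r}$, then $|\theta(us_\kappa)|\leq C_u\theta(s_\kappa)$ with $C_u$ independent of $\kappa$.
\end{lemma}
\begin{proof}
Both $f_i$ and $p_1-f_i$ preserve $K^+$, which gives the first claim. The $f_i$ are the Chevalley generators of a maximal nilpotent subalgebra of the loop algebra of $\mathfrak{sl}_\ell$, and this subalgebra contains the differences $J_{a,r}-J_{b,r}$. Hence a polynomial in the $J_{a,r}$ is a linear combination of words in the $f_i$, with coefficients in $\mathbb{R}[p_\ell,p_{2\ell},\dots]$. The second claim follows because $\theta$ is multiplicative.
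\end{proof}

We denote by $\kappa[\nu^0,\dots,\nu^{\ell-1}]$ the partition obtained from $X_n$ by raising the $i$-th highest bead of the runner $a$ by $\nu^a_i$ steps along its runner, for all $a$ and $i$.

\begin{lemma}\label{lem:rock}
Let $\mu$ be a partition of $m$, let $n_{a+1}-n_a>2m$ for all $a$, and let $\kappa=\kappa(n)$.
\begin{itemize}
\item[(1)] For $1\leq k\leq\ell-1$ the cone $K^+$ contains
\[
\sum_{\nu,\rho}\langle\overline{T}_\mu,s_\nu s_{\rho'}\rangle\,s_{\kappa[\emptyset,\dots,\emptyset,\rho,\nu,\emptyset,\dots,\emptyset]},
\]
where $\rho$ stands on the runner $k-1$ and $\nu$ on the runner $k$.
\item[(2)] $\sum_\nu\langle\overline{T}_\mu,s_\nu\rangle s_{\kappa[\nu,\emptyset,\dots,\emptyset]}=T_{\kappa[\mu,\emptyset,\dots,\emptyset]}$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The sum is $T_\lambda$ for the $\ell$-regular partition $\lambda=\kappa[\emptyset,\dots,\mu,\dots,\emptyset]$, with $\mu$ on the runner $k$. This is a special case of the known decomposition numbers of Rouquier blocks. In case (Q) they are due to Chuang--Tan \cite{CT} and Leclerc--Miyachi \cite{LM}, see also \cite{JLM}. In case (M) they are due to Turner \cite[Theorem 132]{Turner}: the adjustment matrix of a Rouquier block is the product, over the runners $1,\dots,p-1$, of the decomposition matrices of the Schur algebras. See also \cite{EK}.

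(2) Put $\lambda=\kappa[\mu,\emptyset,\dots,\emptyset]$, so that $\lambda'=\kappa'+\ell\mu'$. Call a partition $\sigma$ of size $|\lambda|$ with core $\kappa$ \emph{bad} if it has a non-empty component on a runner $a\geq1$. Comparing the sums of the beads above the position $\ell(n_0+m)$, we see that $\sigma\not\trianglelefteq\lambda$ for bad $\sigma$. Hence $d_{\sigma'\lambda'}=0$ for bad $\sigma$. For $|\nu|=m$, the Murnaghan--Nakayama rule gives
\[
s_{\kappa'}(x)s_{\nu'}(x^\ell)=s_{\kappa'+\ell\nu'}+(\text{a linear combination of the }s_{\sigma'}\text{ with bad }\sigma).
\]
We compare the coefficients of $L_{\lambda'}$, using (T3) on the left-hand side. This shows that $d_{\kappa'+\ell\nu',\lambda'}$ is the coefficient of $\overline{L}_{\mu'}$ in $s_{\nu'}$, which is $\langle\overline{T}_\mu,s_\nu\rangle$.
\end{proof}

\subsection{A zero-free sector}
In Sections 2.4 and 2.5 we assume that $E$ is weakly positive and that $\theta(s_\kappa)>0$ for every core $\kappa$. Write $1/E=\sum_jc_jz^j$, so that $c_j=(-1)^j\theta(h_j)$. For a bead set $X$ of charge $N$ and a large $m$, the Jacobi--Trudi formula gives
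\[
\tau(X):=\det[c_{x-j}]_{x\in X\cap[-m,\infty),\ -m\leq j<N}=(-1)^{|\lambda(X)|}\theta(s_{\lambda(X)}),
\]
where rows and columns are in increasing order. We say that a Laurent polynomial $A$ is \emph{$X$-null} if $[z^x](A/E)=0$ for all $x\in X$. If $X$ is closed, then $\tau(X)\neq0$. Hence no non-zero $X$-null Laurent polynomial has degree less than $N$, and there is a unique monic one of degree $N$, which we denote by $A_X$. By Cramer's rule,
\begin{equation}\label{eq:Cramer}
[z^y](A_X/E)=(-1)^{\#\{x\in X:x>y\}}\,\frac{\tau(X\cup\{y\})}{\tau(X)}\qquad(y\notin X).
\end{equation}
For $1\leq k\leq\ell$ and $w\in\mathbb{C}$ we put
\[
w_j:=w\xi^{k-1-2j}\quad(0\leq j<k),\qquad t:=w_j^\ell=(-1)^{k-1}w^\ell.
\]

\begin{lemma}\label{lem:sector}
Let $X$ be closed of charge $N$, let $1\leq k\leq\ell-1$, and let $w\neq0$ satisfy $|\arg w|<\pi/\ell$. Then no non-zero $X$-null complex Laurent polynomial of degree less than $N+k$ vanishes at all of $w_0,\dots,w_{k-1}$.
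\end{lemma}
\begin{proof}
Firstly, let $Y$ be closed of charge $N'$, and let $y<y'$ be points outside $Y$ such that $Y\cup\{y\}$ and $Y\cup\{y'\}$ are closed. We claim that
\begin{equation}\label{eq:exchange}
A_{Y\cup\{y'\}}=A_{Y\cup\{y\}}+cA_Y\quad\text{with }c>0.
\end{equation}
The relation holds with some real $c$, since the difference is $Y$-null of degree at most $N'$. Divide it by $E$ and take the coefficient of $z^{y'}$, which is zero on the left. We have $|\lambda(Y\cup\{y'\})|-|\lambda(Y)|=y'-N'$. So by \eqref{eq:Cramer} the coefficient for $A_Y$ has the sign $(-1)^{\#\{x\in Y:x>y'\}+y'-N'}$. The coefficient for $A_{Y\cup\{y\}}$ has the opposite sign, because only the charge changes in this expression. Hence $c>0$.

Next, choose closed sets $X=Y_0\subset Y_1\subset\cdots\subset Y_\ell=X+\ell$, adding one bead at a time, and put $Y_{j+\ell}:=Y_j+\ell$ for all $j\in\mathbb{Z}$. Then $A_{Y_{j+\ell}}=z^\ell A_{Y_j}$. Let $y_j$ be the element of $Y_{j+1}\setminus Y_j$. If $y_j>y_{j+1}$, we replace $Y_{j+1}$ by the closed set $Y_j\cup\{y_{j+1}\}$, and do the same periodically. This decreases $\sum_{j=0}^{\ell-1}|\lambda(Y_j)|$. After finitely many steps the sequence $(y_j)$ is increasing, and then $A_{Y_j}=z^{N+j}$. Returning to the original chain, define the matrix $M$ by $A_{Y_j}=\sum_iM_{ji}z^{N+i}$. By \eqref{eq:exchange}, $M$ is a finite product of $\ell$-periodic bidiagonal matrices $1+U$ with non-negative entries and $U^2=0$.

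Now suppose that $A$ is a counterexample. Then $A=\sum_{j<k}b_jA_{Y_j}$. If $t$ is real, we may take the $b_j$ real, since the set of the $w_j$ is then closed under conjugation. Extend $b$ to $\mathbb{Z}$ by $b_j=0$ for $k\leq j<\ell$ and $b_{j+\ell}=t^{-1}b_j$. The sequence $a:=bM$ is non-zero, and
\[
a_i=\sum_rt^r[z^{N+i+\ell r}]A=\frac1\ell\sum_{v^\ell=t}A(v)v^{-N-i}.
\]
Let $\psi$ be the least value of $|\arg v|$ among the roots $v$ of $v^\ell=t$ with $A(v)\neq0$. These roots differ from the $w_j$, so $\psi>k\pi/\ell$.

Fix $0<\eta<1/|w|$ and apply $r$ times the map $a_i\mapsto a_i+\eta a_{i-1}$. It multiplies the term of $v$ by $(1+\eta v)^r$, and $|1+\eta v|$ is strictly decreasing in $|\arg v|$. Hence the real part of the resulting sequence is, up to positive factors, equal to $\cos(i\psi+\varphi_r)+o(1)$ as $r\to\infty$, uniformly in $i$. (For non-real $t$ a single root dominates. For real $t$ the sequence is real, and either a conjugate pair dominates, or $\psi=\pi$ and $\varphi_r\in\pi\mathbb{Z}$.) For large $r$ its sign changes have density at least $\psi/\pi>k/\ell$. Indeed, if $\psi<\pi$, each half-period of the cosine contains a sample at which $|\cos|\geq\cos(\psi/2)$, and the case $\psi=\pi$ is clear.

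On the other hand, $\operatorname{Re}b$ has at most $k$ non-zero terms in each period. A non-negative bidiagonal matrix is variation diminishing \cite[Chapter 5]{Karlin}, so it does not increase the upper density of sign changes. Thus this density is at most $k/\ell$, a contradiction.
\end{proof}

\subsection{Approximating polynomials}
Let $1\leq n_0\leq\cdots\leq n_{\ell-1}$. Put $X=X_n$, $\kappa=\kappa(n)$ and $N=\sum_an_a$, and let $x_a=a+\ell(n_a-1)$ be the highest bead of the runner $a$. Let $A_a$ be the multiple of $A_{X\setminus\{x_a\}}$ with $[z^{x_a}](A_a/E)=1$. It is a polynomial of degree $N-1$, and
\begin{equation}\label{eq:B}
A_a(z)/E(z)=\sum_{b=0}^{\ell-1}z^{x_b}B_{ab}(z^\ell),\qquad B_{ab}\in\mathbb{R}[[t]],\quad B_{ab}(0)=\delta_{a,b}.
\end{equation}
For $1\leq k\leq\ell$ we define
\[
Q^n_k(w):=\frac{\det[A_a(w_j)]_{0\leq a,j<k}}{t^{(n_0-1)+\cdots+(n_{k-1}-1)}\det[w_j^a]_{0\leq a,j<k}}.
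\]

\begin{lemma}\label{lem:Q}
\begin{itemize}
\item[(1)] As formal series in $w$,
\[
Q_k^n(w)=\prod_{j<k}E(w_j)\cdot\det[B_{ab}(t)]_{0\leq a,b<k}+O(w^{\ell(n_k-n_{k-1})}),
\]
with no error term if $k=\ell$.
\item[(2)] $Q_k^n$ is a polynomial with $Q^n_k(0)=1$, and its coefficient of $w^r$ has modulus at most $(\ell^2\theta(p_1))^r/r!$. Moreover, $Q_1^n$ has non-negative coefficients and $Q_\ell^n=1$.
\item[(3)] $Q_k^n$ has no zeros in the sector $|\arg w|<\pi/\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $w_j^{x_b}=w_j^bt^{n_b-1}$, (1) follows from \eqref{eq:B} and the Cauchy--Binet formula. Put $X':=X\setminus\{x_0,\dots,x_{k-1}\}$, a closed set of charge $N-k$. The polynomials $A_0,\dots,A_{k-1}$ are linearly independent, $X'$-null and of degree less than $N$. So for $k<\ell$, (3) follows from Lemma \ref{lem:sector}. For $k=\ell$ it follows from (2).

To prove (2), let $v_y$ stand for the functional $C\mapsto[z^y](C/E)$ on polynomials. It is zero for $y<0$. On the polynomials of degree less than $N$, consider the $N$ functionals given by the $v_x$ with $0\leq x\in X'$ and by the evaluations at the $w_j$. Their determinant in the monomial basis is $\pm\tau(X)\det[A_a(w_j)]$.

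We compute this determinant again, in the basis consisting of $1,\dots,z^{k-1}$ and $z^i\prod_j(z-w_j)$, $0\leq i<N-k$. Let $S$ be the shift $v_y\mapsto v_{y+1}$, and put $\rho(S):=\prod_j(1-w_jS)$ and $g_y:=\rho(S)v_y$. The value of $v_x$ on $C\prod_j(z-w_j)$ is $g_{x-k}(C)$. Hence
\begin{equation}\label{eq:twoways}
\tau(X)\det[A_a(w_j)]=\pm\det[w_j^a]\,\det\big[g_{x-k}(z^i)\big]_{0\leq x\in X',\ 0\leq i<N-k}.
\end{equation}
Let $S':=f_1+\cdots+f_{\ell-1}$, the shift truncated at the end of each block $[\ell r,\ell r+\ell)$, and put $g'_y:=\rho(S')v_y$. If $y$ lies on one of the runners $0,\dots,\ell-k-1$, then $g_y=g'_y$.

Otherwise write $y=\ell(r-1)+c$ with $\ell-k\leq c<\ell$, and $S^c\rho(S)=U(S)+S^\ell R(S)$ with $\deg U,\deg R<\ell$. Since $\rho(S)$ divides $1-tS^\ell$, it divides $R+tU$. Therefore
\[
g_y\equiv g'_y-t\,g'_{y+\ell}\quad\text{modulo the span of }g_{\ell r},\dots,g_{\ell r+\ell-k-1}.
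\]
In \eqref{eq:twoways} this case occurs for $y=b-k+\ell r$ with $b<k$ and $0\leq r\leq n_b-2$. The functionals $g_{\ell r},\dots,g_{\ell r+\ell-k-1}$ are then rows of the determinant, because $n$ is non-decreasing. Also $g'_y=0$ when $r=0$. So, by induction on $r$, row operations replace each such $g_y$ by $-t\,g'_{y+\ell}$. The new rows are, up to these factors $-t$, the $g'_y$ with $0\leq y\in X-k$. The bead set $X-k$ again represents $\kappa$.

Finally, $1+wS'=e^{wf_1}\cdots e^{wf_{\ell-1}}$ on the span of the $v_y$. Taking into account the sign $(-1)^{|\lambda|}$ in $\tau$, we obtain
\[
Q_k^n(w)=\frac{1}{\theta(s_\kappa)}\,\theta\Big(\prod_{j<k}\big(e^{w_jf_1}\cdots e^{w_jf_{\ell-1}}\big)s_\kappa\Big),
\]
where $s_\kappa$ is taken in charge $N-k$, and the overall sign is fixed by (1) at $w=0$. Now (2) follows from Lemma \ref{lem:bound}, since $\rho(S')=1$ for $k=\ell$.
\end{proof}

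\subsection{Passage to the limit}
We first choose cores along which the runners decouple. Let $\be_0,\dots,\be_{\ell-1}$ be the standard basis of $\mathbb{Z}^\ell$.

\begin{lemma}\label{lem:cores}
Let $E$ be the product of $e^{\varepsilon z}$, $\varepsilon>0$, and a weakly positive series. Then $\theta(s_\kappa)>0$ for every core. Moreover, there is a sequence of vectors $n$, together with positive numbers $r_a=r_a(n)$, along which all the differences $n_{a+1}-n_a$ tend to infinity and
\[
\frac{\theta(s_{\kappa(n+\be_b-\be_a)})}{\theta(s_{\kappa(n)})}\cdot\frac{r_a}{r_b}\longrightarrow0\qquad(a\neq b).
\]
\end{lemma}
\begin{proof}
Let $\kappa$ be a core of size $d$, and let $h(\kappa)$ be the product of its hook lengths. By (T2) and (T4),
\[
\varepsilon^d/h(\kappa)\leq\theta(s_\kappa)\leq\theta(p_1)^dh(\kappa)/d!.
\]
A core has $O(\sqrt d)$ rows and columns, so $h(\kappa)\leq(C\sqrt d)^d$. Hence $\log\theta(s_\kappa)=-\frac d2\log d+O(d)$. On the lattice $\sum_an_a=0$ we have $|\kappa(n)|=\frac\ell2|n|^2+\sum_aan_a$. Thus
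\[
|\log\theta(s_{\kappa(n)})+g(n)|\leq C(1+|n|^2),\qquad g(n):=\tfrac\ell4|n|^2\log(1+|n|^2).
\]
Put $v:=(a-\frac{\ell-1}2)_a$. Fix a large constant $M$. For each large even integer $R$, let $n$ maximize
\[
\log\theta(s_{\kappa(n)})+g(n)-M|n-Rv|^2
\]
on this lattice. Comparison with the point $Rv$ shows that the maximum exists and that $|n-Rv|\leq R/4$, provided that $M$ is large compared with $C$. In particular, $n_{a+1}-n_a\geq R/2$.

Put $\beta:=2M(n-Rv)-\nabla g(n)$ and $r_a:=e^{\beta_a}$. For $e=\be_b-\be_a$, maximality gives
\[
\log\frac{\theta(s_{\kappa(n+e)})}{\theta(s_{\kappa(n)})}-\langle\beta,e\rangle\leq2M-\big(g(n+e)-g(n)-\langle\nabla g(n),e\rangle\big).
\]
The Hessian of $g$ is at least $\frac\ell2\log(1+|n|^2)$ times the identity. So the right-hand side tends to $-\infty$ as $R\to\infty$.
\end{proof}

For an entire function $F$ with $F(0)=1$, let $\mathcal{A}(F)$ be the multiset of the numbers $a$ with $F(-1/a)=0$. If $F$ has non-negative coefficients, every $b\in\mathcal{A}(F)$ satisfies $|\arg b|<\pi$, and $b^{1/\ell}$ denotes the principal root. We put $Z_m:=\{\xi^{m-1-2i}:0\leq i<m\}$ for $1\leq m\leq\ell$. The next proposition is the heart of the paper.

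\begin{proposition}\label{prop:key}
Let $E$ be the product of $e^{\varepsilon z}$, $\varepsilon>0$, and a weakly positive series. Then $E(z)=\Psi(z)Y(z^\ell)$ with $Y\in1+u\mathbb{R}[[u]]$, and the following hold.
\begin{itemize}
\item[(1)] $\Psi$ is entire of exponential type, has non-negative coefficients, and has no zeros in $|\arg z|\leq\pi/\ell$.
\item[(2)] There are classically positive entire functions $F_1,\dots,F_{\ell-1}$ such that
\[
\mathcal{A}(\Psi)=\bigsqcup_{m=1}^{\ell-1}\ \bigsqcup_{b\in\mathcal{A}(F_{\ell-m})}b^{1/\ell}Z_m.
\]
\item[(3)] If $E$ is positive, then $Y$ is classically positive.
\end{itemize}
\end{proposition}
\begin{proof}
We let $n$ run through the sequence of Lemma \ref{lem:cores}, shifted so that $n_0\geq1$, and use the notation of Section 2.5.

\emph{Step 1: the matrix $B$ becomes diagonal.} By \eqref{eq:Cramer}, for $j\geq1$ we have
\[
[t^j]B_{ab}=\pm\,\tau\big((X\setminus\{x_a\})\cup\{x_b+\ell j\}\big)/\tau(X).
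\]
The bead set in the numerator is obtained from $X_{n+\be_b-\be_a}$ by raising the highest bead of the runner $b$ by $j-1$ steps if $a\neq b$, and by $j$ steps if $a=b$. Raising this bead by $i$ steps amounts, up to sign, to applying $h_i$ with each $p_r$ replaced by $J_{b,r}$. So Lemma \ref{lem:bound} gives
\[
|[t^j]B_{ab}|\leq C_j\,\theta(s_{\kappa(n+\be_b-\be_a)})/\theta(s_{\kappa(n)}).
\]
By Lemma \ref{lem:cores}, after passing to a subsequence, the matrix $[B_{ab}r_a/r_b]$ converges coefficientwise to a diagonal matrix $\operatorname{diag}(\delta_0,\dots,\delta_{\ell-1})$ with $\delta_a\in1+t\mathbb{R}[[t]]$.

By Lemma \ref{lem:Q} and Montel's theorem, we may also assume that each $Q_k^n$ converges locally uniformly to an entire function $Q_k$ of exponential type. By Hurwitz's theorem, $Q_k$ has no zeros in $|\arg w|<\pi/\ell$. Principal minors are unchanged by diagonal conjugation, so as formal series
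\begin{equation}\label{eq:Qk}
Q_k(w)=\prod_{j<k}E(w\xi^{k-1-2j})\cdot(\delta_0\cdots\delta_{k-1})\big((-1)^{k-1}w^\ell\big).
\end{equation}
Here $Q_\ell=1$, and we put $Q_0:=1$. We define $\Psi:=Q_1$ and $Y:=1/\delta_0$, so that $E(z)=\Psi(z)Y(z^\ell)$.

\emph{Step 2: positivity in the limit.} Fix partitions $\nu^0,\dots,\nu^{\ell-1}$ of total size $m\geq1$. Let $X_\nu$ be the bead set of $\kappa[\nu^0,\dots,\nu^{\ell-1}]$, and let $X^-$ be $X$ with the $m$ highest beads of each runner removed. The Laurent polynomials $z^{-\ell i}A_a$ with $0\leq i<m$ and $0\leq a<\ell$ form a basis of the $X^-$-null Laurent polynomials of degree less than $N$. Indeed, this space has dimension $\ell m$, and by \eqref{eq:B} the matrix of the coefficients of the series $z^{-\ell i}A_a/E$ on $X\setminus X^-$ is unitriangular. Eliminating the rows indexed by $X^-$ from $\tau(X_\nu)$ and $\tau(X)$, we obtain, for $n$ far enough in the sequence,
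\[
\frac{\tau(X_\nu)}{\tau(X)}=(-1)^{\sum_a(\ell-1-a)|\nu^a|}\det\Big[\,[t^{\nu^b_j-j+i}]B_{ab}\Big]_{(a,i),(b,j)},\qquad1\leq i,j\leq m.
\]
The sign comes from reordering the beads, since each step on the runner $a$ passes exactly $\ell-1-a$ beads.

This determinant is also unchanged by diagonal conjugation of $B$, so it converges to a product of Jacobi--Trudi determinants. Including the sign $(-1)^{\ell m}$ that relates $\tau$ to $\theta$, we get
\begin{equation}\label{eq:limit}
\frac{\theta(s_{\kappa[\nu^0,\dots,\nu^{\ell-1}]})}{\theta(s_\kappa)}\longrightarrow\prod_a\theta_a(s_{\nu^a}),\qquad\text{where }\sum_r\theta_a(h_r)u^r=\delta_a((-1)^{a+1}u).
\end{equation}
The series attached to $\theta_a$ is $E_a(u)=1/\delta_a((-1)^au)$. In particular, $E_0=Y$, so (3) follows from \eqref{eq:limit} and Lemma \ref{lem:rock}(2). In the same way, Lemma \ref{lem:rock}(1) shows that
\[
F_k(u):=\frac{E_k(u)}{E_{k-1}(-u)}=\frac{\delta_{k-1}((-1)^ku)}{\delta_k((-1)^ku)}\qquad(1\leq k\leq\ell-1)
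\]
is classically positive.

\emph{Step 3: the functional equations.} It follows from \eqref{eq:Qk} that
\begin{equation}\label{eq:QQ}
Q_k(\xi w)\,Q_k(\xi^{-1}w)=F_k(w^\ell)\,Q_{k-1}(w)\,Q_{k+1}(w)\qquad(1\leq k\leq\ell-1).
\end{equation}
Since $Q_{k\pm1}$ do not vanish on $[0,\infty)$, the series $F_k(w^\ell)$ continues analytically along this half-line. It has non-negative coefficients, so it is entire by Pringsheim's theorem. For $w>0$ the right-hand side of \eqref{eq:QQ} is then non-zero. Therefore every $Q_k$ is zero-free on the \emph{closed} sector $|\arg w|\leq\pi/\ell$. This completes the proof of (1).

Again by \eqref{eq:Qk}, for $1\leq k\leq\ell$ we have
\[
\Psi(z)=\frac{Q_k(\xi^{1-k}z)}{Q_{k-1}(\xi^{-k}z)}\prod_{j=1}^{k-1}F_j((-1)^jz^\ell).
\]
If $(k-1)\pi/\ell\leq\arg z\leq k\pi/\ell$, the fraction is holomorphic and non-zero at $z$. The same holds in the lower half-plane by conjugation. Hence the zeros of $\Psi$ are, with multiplicities, the zeros of the functions $F_j((-1)^jz^\ell)$ in the regions $|\arg z|\geq j\pi/\ell$.

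Put $m=\ell-j$ and $a=-1/z$. An element $b\in\mathcal{A}(F_j)$ contributes the solutions of $a^\ell=(-1)^{m-1}b$ with $|\arg a|\leq m\pi/\ell$. Since $|\arg b|<\pi$, these form the set $b^{1/\ell}Z_m$. This proves (2).
\end{proof}

\section{The classification}
\subsection{Positivity of the examples}
\begin{lemma}\label{lem:examples}
The series $\Psi_\omega$ is positive for every $\omega\in\Omega$. If $Y$ is classically positive, then $Y(z^\ell)$ is positive.
\end{lemma}
\begin{proof}
The second claim follows from \eqref{eq:Cauchy} for the ordinary general linear group, since $\overline{L}_\lambda(x^\ell)=L_{\ell\lambda}(x)$. For the first claim, by taking products and limits, it suffices to show that $T_\lambda(Z_\bk)\geq0$ for all $\lambda$ and $\bk$.

In case (Q), $T_\lambda(Z_\bk)$ is zero or is the quantum dimension of an indecomposable tilting module of $G_k$, where $k=k_1<\ell$. Such a module either is a simple Weyl module with highest weight in the fundamental alcove, or has quantum dimension zero \cite{AP}. In the former case the quantum dimension at $q=\xi$ is a product of ratios of positive sines.

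In case (M) we use the following facts \cite{Donkin93}, \cite[Chapter II.E]{Jantzen}. Tensor products and direct summands of tilting modules are tilting. The indecomposable polynomial tilting modules of $GL(V)$ are the indecomposable summands of tensor products of exterior powers of $V$. The exterior powers of $V\otimes W$ are tilting for $GL(V)\times GL(W)$. Hence $T_\lambda(\{x_iy_j\})$ is a non-negative combination of the $T_\mu(x)T_\nu(y)$. It therefore suffices to evaluate $T_\lambda$ at a single set $\{\eta^{k-1-2i}:0\leq i<k\}$ with $k\leq p$ and $\eta=e^{\pi\sqrt{-1}/p^s}$.

This set is the spectrum of $\operatorname{diag}(\eta,\eta^{-1})$ in the formal character of the $k$-dimensional simple $SL_2$-module $V$, which is tilting. Each exterior power of $V$ is a summand of a tensor power, or is trivial or zero. So $T_\lambda$ restricts to the character of a tilting $SL_2$-module. Consider an indecomposable tilting $SL_2$-module with highest weight $m$. If $m<p^s-1$, its character at $\eta$ is a sum of positive numbers $\sin(\pi j/p^s)/\sin(\pi/p^s)$ with $1\leq j\leq m+1$. If $m\geq p^s-1$, its character is divisible by that of the $s$-th Steinberg module, which vanishes at $\eta$.
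\end{proof}

\subsection{Main theorem}
\begin{theorem}\label{thm:main}
A series $E\in1+z\mathbb{R}[[z]]$ is weakly positive if and only if
\[
E(z)=\Psi_\omega(z)\,Y(z^\ell)\qquad\text{with }\omega\in\Omega\text{ and }Y\in1+u\mathbb{R}[[u]].
\]
The pair $(\omega,Y)$ is unique. The series $E$ is positive if and only if, in addition, $Y$ is classically positive.
\end{theorem}
\begin{proof}
Both sufficiency statements follow from Lemma \ref{lem:examples}.

\emph{Uniqueness.} The largest argument of a point of $Z_\bk$ is $\pi\sum_s(k_s-1)/\ell^s$. This number is less than $(\ell-1)\pi/\ell$, and it determines $\bk$. In particular, $\Psi_\omega$ has no zeros in $|\arg z|\leq\pi/\ell$.

Suppose that $\Psi_\omega/\Psi_{\omega'}$ is a series in $z^\ell$. This meromorphic function is invariant under $z\mapsto\xi^2z$ and has neither zeros nor poles in the closed sector, so it has none at all. Thus $\mathcal{A}(\Psi_\omega)=\mathcal{A}(\Psi_{\omega'})$. On each circle we recover the sets $\alpha Z_\bk$ one after another from the largest remaining argument, so the parameters $\alpha_{\bk,i}$ agree. Then the ratio is $e^{(\gamma-\gamma')z}$, which forces $\gamma=\gamma'$.

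\emph{The zeros.} Let $E$ be weakly positive and $\varepsilon>0$. By Proposition \ref{prop:key} we write $e^{\varepsilon z}E(z)=\Psi(z)Y(z^\ell)$. We claim that $\mathcal{A}(\Psi)$ is a disjoint union of sets $\alpha Z_\bk$ with $\alpha>0$ and $\bk\in\mathcal{K}$.

In case (Q) we use the Edrei--Thoma theorem \cite{ASW}, \cite{Edrei}. It says that the classically positive series are exactly
\begin{equation}\label{eq:ET}
e^{cu}\prod_i\frac{1+a_iu}{1-b_iu},\qquad c,a_i,b_i\geq0,\quad\sum_i(a_i+b_i)<\infty.
\end{equation}
Hence $\mathcal{A}(F_j)\subset(0,\infty)$, and the claim follows from Proposition \ref{prop:key}(2).

In case (M), classical positivity is the same as positivity, and we iterate. Let $F$ be a positive entire function. Proposition \ref{prop:key} gives $e^zF(z)=\widetilde\Psi(z)\widetilde Y(z^p)$ with $\widetilde Y$ positive. The function $\widetilde Y(z^p)=e^zF/\widetilde\Psi$ is meromorphic, is invariant under $z\mapsto\xi^2z$, and has no poles in $|\arg z|\leq\pi/p$. So $\widetilde Y$ is entire. Since $1+bz^p=\prod_{\zeta\in Z_p}(1+b^{1/p}\zeta z)$, we conclude that
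\begin{equation}\label{eq:rec}
\mathcal{A}(F)=\bigsqcup_{m=1}^{p}\ \bigsqcup_{b\in\mathcal{A}(F^{(m)})}b^{1/p}Z_m
\end{equation}
for some positive entire functions $F^{(1)},\dots,F^{(p)}$.

Start from Proposition \ref{prop:key}(2) and apply \eqref{eq:rec} repeatedly. All arguments stay in $(-\pi,\pi)$, so the principal roots are compatible. After $r$ steps, $\mathcal{A}(\Psi)$ is decomposed into clusters
\[
\alpha Z_{(k_1,\dots,k_r,1,1,\dots)}\qquad\text{with }\alpha\in\mathbb{C},\quad|\arg\alpha|<\pi/p^r,\quad k_1\leq p-1.
\]
Each cluster of the step $r+1$ is a union of $k_{r+1}$ clusters of the step $r$. If $k_{r+1}=1$, it has the same $\alpha$ as before. A fixed circle contains finitely many points of $\mathcal{A}(\Psi)$, so the decomposition on it stabilizes. The corresponding numbers $\alpha$ satisfy $|\arg\alpha|<\pi/p^r$ for all large $r$, so they are positive. The claim follows.

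\emph{The exponential factor.} Since $\Psi$ has exponential type, Lindel\"of's theorem \cite[Theorem 2.10.1]{Boas} says that the sums of the $a\in\mathcal{A}(\Psi)$ with $|a|\geq\delta$ are bounded as $\delta\to0$. Each set $\alpha Z_\bk$ lies on a circle and has the positive sum $\alpha\chi_\bk(1)$. Thus $\sum\alpha_{\bk,i}\chi_\bk(1)<\infty$, and hence $\sum_{a\in\mathcal{A}(\Psi)}|a|<\infty$.

By Hadamard's theorem, $\Psi(z)=e^{\gamma_\varepsilon z}\prod_a(1+az)$ with $\gamma_\varepsilon$ real, and the product has exponential type zero. Since $\Psi\geq1$ on $[0,\infty)$, we get $\gamma_\varepsilon\geq0$. So $E$ has the required form with $\gamma=\gamma_\varepsilon-\varepsilon\geq-\varepsilon$. The uniqueness argument did not use the sign of $\gamma$. Therefore $\gamma$ does not depend on $\varepsilon$, and $\gamma\geq0$.

Finally, if $E$ is positive, then $Y$ is classically positive by Proposition \ref{prop:key}(3).
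\end{proof}

\subsection{Extremal characters of $H_\infty$ and $G_\infty$}
\begin{proof}[Proof of Theorem A]
Every homomorphism $K\to\mathbb{R}$ extends to $\Lambda$, for instance by $p_{\ell r}\mapsto0$. We have $\log E(z)=\sum_m(-1)^{m-1}\theta(p_m)z^m/m$. So by Theorem \ref{thm:main}, the homomorphisms on $K$ that are non-negative on $K^+$ correspond bijectively to the points $\omega\in\Omega$, with
\[
\theta(p_1)=|\omega|,\qquad\theta(p_m)=\sum_{\bk,i}\alpha_{\bk,i}^m\chi_\bk(m)\quad(m\geq2,\ \ell\nmid m).
\]
Now apply Proposition \ref{prop:ring}(1). In case (M), let $\varphi^\lambda$ be the Brauer character of $D^\lambda$. For a $p$-regular $g\in S(n)$ of cycle type $\rho$, the Frobenius formula and (T4) give $p_\rho=\sum_\lambda\varphi^\lambda(g)T_\lambda$. Hence
\[
\sum_\lambda P_n(D^\lambda)\frac{\varphi^\lambda(g)}{\dim D^\lambda}=\theta_\omega(p_\rho),
\]
which is the stated formula.
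\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{prop:ring}(2), we have to list the positive series with $E(1)<\infty$. In case (Q) we combine Theorem \ref{thm:main} with \eqref{eq:ET}. The condition $E(1)<\infty$ means that $b_i<1$ for all $i$.

In case (M) we apply Theorem \ref{thm:main} repeatedly. It shows that the positive series are exactly the coefficientwise convergent products $\prod_{r\geq0}\Psi_{\omega_r}(z^{p^r})$, with arbitrary and uniquely determined $\omega_r\in\Omega$. Since $1+|\omega|\leq\Psi_\omega(1)\leq e^{C|\omega|}$, the condition $E(1)<\infty$ is equivalent to $\sum_r|\omega_r|<\infty$.
\end{proof}

\begin{remark}
For $p=2$ the set $\mathcal{K}$ is the set of finite subsets $I\subset\{2,3,\dots\}$, and $\chi_I(m)=\prod_{s\in I}2\cos(\pi m/2^s)$. The subset $I=\{2\}$ with $\alpha=2^{-1/2}$ gives the Brauer character with the value $\pm2^{(1-m)/2}$ on an $m$-cycle, which comes from the basic spin modules. For $\ell=2$ in case (Q) only $I=\emptyset$ occurs. Thus the boundary of the modular branching graph is strictly larger than that of its quantum counterpart.
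\end{remark}

\end{document}
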